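# Singular minimizing cones for the thin one-phase problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $s\in(0,1)$ we construct a homogeneous global minimizer of the thin (fractional) one-phase problem in dimension $n=8$ whose free boundary is singular. This proves a conjecture of Engelstein, Kauranen, Prats, Sakellaris and Sire, and also covers the range $s<1/2$. In dimension $7$ we construct a singular cone that is a local minimizer. The proof uses a Mayer field in the half space and a Hardy inequality with a trace remainder.

## 1. Introduction

Fix $s\in(0,1)$. For $u\ge0$ on $\mathbb R^n\times[0,\infty)$, with last coordinate $z$, consider

$$J(u;B)=\int_{B\cap\{z>0\}}z^{1-2s}|\nabla u|^2+\Lambda\,\big|\{u(\cdot,0)>0\}\cap B\big| .$$

Multiplying $u$ by a constant changes $\Lambda$, so we fix $\Lambda=2\pi s^2/\sin\pi s$. A *competitor* for $U$ is a function $u\ge0$ of locally finite energy that equals $U$ outside some ball $B$ centred at $0$. We call $U$ a *global minimizer* if $J(U;B)\le J(u;B)$ for all competitors.

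**Known results.** Caffarelli, Roquejoffre and Sire [4] introduced this problem. Let $k_s^*\le\infty$ be the least $n$ for which there is a homogeneous minimizer with non-flat free boundary. Free boundaries of minimizers are regular outside a set of dimension at most $n-k_s^*$.

- De Silva and Savin [6] proved $k_s^*\ge3$ for $s=1/2$. Engelstein, Kauranen, Prats, Sakellaris and Sire [7] proved it for all $s$.
- Fernández-Real and Ros-Oton [8] proved that axially symmetric stable cones are flat for $n\le5$. They conjectured that all stable cones are flat for $n\le6$.
- For the classical one-phase problem, De Silva and Jerison [5] found a singular minimizer in dimension $7$.

The authors of [7] note that no thin analogue of [5] is known. They conjecture that $k_s^*\le8$ for $s\ge1/2$, and leave $s<1/2$ open. To my knowledge, no singular minimizer was known for any $s$ in any dimension. Singular minimizers of the fractional perimeter, a different functional, were found recently [9, 10, 11]. We do not use them.

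**New results.**

**Theorem 1.** For every $s\in(0,1)$ there are $\beta\in(1,1.62)$ and an $s$-homogeneous global minimizer $U$ in dimension $n=8$ with
$$\{U(\cdot,0)>0\}=\{(x,y)\in\mathbb R^4\times\mathbb R^4:\ |y|<\beta|x|\}.$$
Hence $k_s^*\le8$.

By Fubini's theorem, adding variables gives minimizers with an $(n-8)$-dimensional singular set for all $n\ge8$.

**Theorem 2.** For every $s\in(0,1)$ there are $\beta,\varepsilon>0$ and an $s$-homogeneous $U$ in dimension $n=7$, with $\{U(\cdot,0)>0\}=\{|y|<\beta|x|\}\subset\mathbb R^4\times\mathbb R^3$, that has the following property. We have $J(U;B)\le J(u;B)$ for all competitors $u(X)=U(X+\Psi(X))$, where $\Psi$ is Lipschitz, has no $z$-component, and satisfies $|\Psi(X)|\le\varepsilon|X|$.

In particular this cone is stable under horizontal domain variations supported away from the vertex. I do not prove that it is a global minimizer.

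**Method.** Alvino, Ferone and Volpicelli [2] prove sharp Hardy inequalities with a trace remainder. They foliate the space of graphs by solutions and compute the boundary flux of the associated divergence-free Mayer field. We apply this idea to solutions whose free boundaries are hyperboloids. The boundary flux produces the measure term of $J$, with an error of the wrong sign. We absorb that error into the Weierstrass excess by a nonlinear trace Hardy inequality, proved with a second vector field. See [1] for calibrations in the space of graphs in general.

## 2. Two Heun functions

Let $n=p+q$ with $p,q\ge3$. For $\beta>0$ put $\alpha=1/\beta$, $\delta=\beta-\alpha$, $\kappa=(p\beta-q\alpha)/2$, and
$$(s_2,\delta_2,\kappa_2,L_2)=(s,\delta,\kappa,\beta),\qquad (s_1,\delta_1,\kappa_1,L_1)=(-s,-\delta,-\kappa,\alpha).$$
Define
$$D_i(a)=1+\delta_ia-a^2=(1+L_ia)(1-a/L_i),$$
$$w_2(a)=|1+\beta a|^{p/2}|1-\alpha a|^{q/2},\qquad w_1(a)=w_2(-a).$$
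For a parameter $\omega$ consider
$$\frac{D_i}{w_i}(aw_ig_i')'=\Big(\frac{s^2}{4a}-\frac{s_i\omega}2\Big)g_i.\tag{1}$$
Write
$$c=\frac{2\omega}{n-2},\qquad\hat\omega=\omega+\frac{s\delta}2,\qquad m_i=\frac{2ag_i'}{s_ig_i}.$$
Equation (1) says that $\mathcal R_i[m_i]=0$, where
$$\mathcal R_i[m]=D_im'+\Big(\kappa_i-\frac n2a\Big)m+\omega-\frac{s_i}{2a}(1-D_im^2).$$
For any test function $\tilde m$, with $\tilde g>0$ defined by $\tilde g'/\tilde g=s_i\tilde m/(2a)$, we have
$$\big[w_ig_i\tilde g(\tilde m-m_i)\big]'=\frac{w_i}{D_i}g_i\tilde g\,\mathcal R_i[\tilde m].\tag{2}$$

**Lemma 3.** There are $\beta,\omega>0$, with $\beta>1$ if $p=q$, and solutions $g_i=a^{s_i/2}\hat g_i$ of (1), with $\hat g_i$ analytic and positive on $[0,\infty)$ and $\hat g_i(0)=1$, such that:

(a) $cL_i<1$, $\ \frac c{c+a}\le m_i\le\frac1{1+L_ia}$, and $am_i=c+O(1/a)$ as $a\to\infty$;

(b) $0<\hat\omega+\kappa_i<(1+s_i)/c$, and $2\omega\ge\alpha+\beta-s\delta/2$;

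(c) $(1+L_ia)m_i$ is nonincreasing on $[0,L_i]$.

*Proof.* First fix $\beta$ and treat the two indices separately. Equation (1) becomes
$$(a^{1+s_i}w_i\hat g_i')'=\frac{s_i}2a^{s_i}\frac{w_i}{D_i}\Big(\frac{n+s_i}2a-\hat\omega-\kappa_i\Big)\hat g_i .$$
On $(0,L_i)$ this is a Sturm–Liouville problem of Jacobi type with bounded potential. Take its ground state with natural boundary conditions. At both ends it is the Frobenius solution of exponent $0$. So it is positive on $[0,L_i]$ and continues analytically to $[0,\infty)$. The eigenvalue determines $\omega=\omega^{(i)}(\beta)$, which is continuous in $\beta$ by the Rayleigh principle.

*Comparison.* We treat $i=2$. For $i=1$, exchange $(p,\alpha)$ with $(q,\beta)$ and replace $s$ by $-s$.

For $\tilde m=1/(1+ha)$, the bracket in (2) vanishes at $0$ and $\beta$. So $\mathcal R_2[\tilde m]$ changes sign in $(0,\beta)$ or vanishes identically. Its value at $0$ is $\hat\omega+\kappa-(1+s)h$.

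- For $h=\beta$, the function $(1+\beta a)\mathcal R_2[\tilde m]$ is affine with slope $(\frac n2-1)(c\beta-1)$. At $a=-\alpha$ it equals $\frac12(p-2-s)(\alpha+\beta)>0$. So it changes from positive to negative in $(0,\beta)$. Hence $c\beta<1$ and $\hat\omega+\kappa>0$.
- For $\omega>0$ and $h=1/c$, the function $(1+a/c)^2\mathcal R_2[\tilde m]$ is affine. At $a=-c$ it equals $-(1+\frac s2)D_2(-c)/c<0$. So it changes from negative to positive in $(0,\beta)$. Its signs at $0$ and $\beta$ give
$$\hat\omega+\kappa<\frac{1+s}c,\qquad\Big(\omega-\frac{s\alpha}2\Big)(c+\beta)>\frac q2c(\alpha+\beta).\tag{3}$$

Suppose $\omega>0$. Integrating (2) from $0$ and from $\beta$ gives the two bounds on $m_2$ in (a), strictly on $(0,\beta)$. They persist for $a>\beta$, where $D_2<0$, as long as $g_2>0$. Hence $g_2$ never vanishes and has a positive limit at infinity. For $h=1/c$ the right side of (2) is $O(a^{n/2-3})$, so $m_2-\tilde m=O(a^{-2})$.

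*Matching.* Using $\tilde m=0$ in (2) shows that $\omega^{(2)}>0$. The first comparison gives
$$-\kappa-\tfrac{s\delta}2<\omega^{(2)}<(\tfrac n2-1)\alpha,\qquad \kappa-\tfrac{s\delta}2<\omega^{(1)}<(\tfrac n2-1)\beta .$$
So $\omega^{(2)}-\omega^{(1)}$ is positive for small $\beta$ and negative for large $\beta$. Choose $\beta$ at a zero.

If $p=q$, the difference is positive at $\beta=1$, so we can take $\beta>1$. Indeed, either $\omega^{(1)}\le0$, or $0<m_1<1$ and, by (2),
$$\mathcal R_2[m_1]=\omega^{(2)}-\omega^{(1)}-\tfrac sa(1-D_2m_1^2)$$
vanishes somewhere in $(0,1)$.

Adding the second inequality in (3) to its analogue for $i=1$ completes (b).

*Proof of (c).* Let $Y=(1+\beta a)m_2$, and suppose $Y'(a_0)>0$ for some $a_0\in(0,\beta)$. Put $Y_0=Y(a_0)\in(c\beta,1)$ and $\tilde m=Y_0/(1+\beta a)$. Wherever $Y=Y_0$ in $(0,\beta)$, the derivative $Y'$ has the sign of $-\mathcal R_2[\tilde m]$.

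The function $a(1+\beta a)\mathcal R_2[\tilde m]$ is a quadratic with leading coefficient $(\frac n2-1)(c\beta-Y_0)<0$. It is therefore negative on $(0,a_0]$ or on $[a_0,\beta]$.

In the first case $Y'>0$ at the first point where $Y=Y_0$, although $Y(0)>Y_0$. In the second case $Y(\beta)\ge Y_0$, although
$$\mathcal R_2[\tilde m](\beta)=\tfrac q2(\alpha+\beta)(m_2-\tilde m)(\beta)<0.$$
Both are impossible. ∎

## 3. The foliation

Write $X=(x,y,z)\in\mathbb R^p\times\mathbb R^q\times(0,\infty)$. We work off the *axes* $\{|x||y|=0\}$. For $t\in\mathbb R$, let $-a_1\in(-\alpha,0)$ and $a_2\in(0,\beta)$ be roots of
$$\frac{|x|^2}{\lambda+\alpha}+\frac{|y|^2}{\lambda-\beta}+\frac{z^2}\lambda=t .\tag{4}$$
Define $\sigma$ by $z^2=\sigma a_1a_2$, and put $\tau=t/\sigma\in(-\beta,\alpha)$. These are the classical ellipsoidal coordinates:
$$|x|^2=\frac{(\sigma+\alpha t)(\alpha-a_1)(\alpha+a_2)}{\alpha(\alpha+\beta)},\qquad |y|^2=\frac{(\sigma-\beta t)(\beta+a_1)(\beta-a_2)}{\beta(\alpha+\beta)}.\tag{5}$$
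We use the notation
$$\ell=a_1+a_2,\quad\nu_i=\frac{a_i}\ell,\quad\pi_1=1+\tau a_1,\quad\pi_2=1-\tau a_2,\quad\xi=\tau(a_1-a_2),$$
$$\Pi=(1+\alpha\tau)(1-\beta\tau),\qquad\varpi=(1+\alpha\tau)^{p/2-1}(1-\beta\tau)^{q/2-1}.$$
Then $|X|^2=\sigma(\Pi+\tau^2-\xi)$. At fixed $t$, omitting the angular variables,
$$|dX|^2=\frac{\pi_1\pi_2}{4\sigma\Pi}d\sigma^2+\sum_i\frac{\sigma\pi_i}{4\nu_iD_i}da_i^2,\qquad z\,dX=C\sigma^{n/2}\varpi\,\ell\,\pi_1\pi_2\frac{w_1w_2}{D_1D_2}\,d\sigma\,da_1da_2.\tag{6}$$
Functions with index $i$ are evaluated at $a_i$ unless stated otherwise.

Put $G(\tau)=g_2(1/\tau)/g_2(\infty)$ for $\tau>0$, $G(\tau)=g_1(1/|\tau|)/g_1(\infty)$ for $\tau<0$, and $G(0)=1$. Then
$$G'/G=-\tfrac s2\gamma,\qquad\gamma(\tau)=am_i(a)\big|_{a=1/|\tau|}=c+O(\tau),$$
with the corresponding index $i$. Our leaves are
$$V(X,t)=z^sf,\qquad f=g_1g_2G=(a_2/a_1)^{s/2}\hat g_1\hat g_2G,$$
and the cone is
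$$U=V(\cdot,0)=|X|^sa_2^s\hat g_1\hat g_2 .$$
It is continuous up to $z=0$ and has locally finite energy by (6). On $z=0$ we have $|X|^2a_2=Q_+$, where $Q=\beta|x|^2-\alpha|y|^2$. So its positivity set is $\{|y|<\beta|x|\}$.

Let $L=\alpha$ if $\tau\ge0$ and $L=\beta$ if $\tau<0$. Set
$$\eta=|\tau|/L\in[0,1),\qquad S=1+L^2\eta,\qquad K_i=D_im_i,\qquad M_i=K_i+c(1-\eta)a_i.$$
Note that $\Pi=S(1-\eta)$.

**Lemma 4.** Each $V(\cdot,t)$ solves $\operatorname{div}(z^{1-2s}\nabla V)=0$ in $\{z>0\}$. The map $t\mapsto V(X,t)$ is a decreasing bijection onto $(0,\infty)$. Moreover
$$V_t=-\frac{sH}{2\sigma\ell}V,\qquad H=\sum_i\frac{K_i+\Pi\gamma a_i}{\pi_i},\qquad\frac{zV_z}V=2s\nu_1+O(a_1),\tag{7}$$
$$C^{-1}\le H\le C,\qquad M_i\le C\pi_i,\qquad\pi_1\pi_2H^2\ge4M_1M_2.\tag{8}$$

*Proof.* Let $h(\lambda)=\frac{s^2}{4\lambda}-\frac{s\omega}2$. By (1) and (6),
$$\frac{\operatorname{div}(z\nabla f)}{zf}=\frac4\sigma\Big[\frac{h(a_2)}{\ell\pi_2}-\frac{h(-a_1)}{\ell\pi_1}-\frac{\tau h(1/\tau)}{\pi_1\pi_2}\Big]=\frac{s^2}{z^2}.$$
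This is the equation for $V$. The axes are removable, since they have codimension at least $3$ and $V$ is locally bounded.

At fixed $X$,
$$\partial_ta_1=\frac{\nu_1D_1}{\sigma\pi_1},\qquad\partial_ta_2=-\frac{\nu_2D_2}{\sigma\pi_2},\qquad\partial_t\tau=\frac\Pi{\sigma\pi_1\pi_2}.$$
This gives $V_t$.

Lemma 3(a) gives $\Pi\gamma\ge c(1-\eta)$ and $K_i\asymp1-a_i/L_i$. One $\pi_i$ is at least $1$, and the other equals $(1-a_i/L_i)+(1-\eta)a_i/L_i$. Together with the AM–GM inequality this proves (8).

By (6),
$$zV_z/V=s(1+\nu_1K_2/\pi_2-\nu_2K_1/\pi_1)+O(a_1a_2).$$
Since $K_i/\pi_i=1+O(a_i)$, this proves (7).

Finally, (5) shows that $(a_1,a_2)\to(\alpha,0)$ as $t\to+\infty$ and $(a_1,a_2)\to(0,\beta)$ as $t\to-\infty$. So $V\to0$ and $V\to\infty$ respectively, locally uniformly in $\{z>0\}$. ∎

## 4. The calibration

Every positive function $u$ can be written as $u(X)=V(X,T(X))$. Put
$$\rho_i=\frac{g_i^2w_i}{D_i},\qquad\Gamma(\tau)=\frac{G^{-1}-G}{s\tau},\qquad\Gamma(0)=c.$$

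**Proposition 5.** Let $I\subset(-\beta,\alpha)$ be an open interval containing $0$. Let $b,\theta,\psi_1,\psi_2$ be locally Lipschitz functions on $(0,\alpha)\times(0,\beta)\times I$, bounded in absolute value by $C\pi_1\pi_2$, with $\theta\ge0$. Put
$$\mathcal A=-\sum_i\frac\ell{\rho_i}\,\partial_{a_i}\Big(\frac{\rho_ia_i\psi_i}{\ell^2}\Big).$$
Assume that almost everywhere
$$\frac n2\theta+\mathcal A\le\Big(\frac n2-2\Big)\Pi b-\frac\tau{\varpi G}\partial_\tau(\varpi G\Pi b),\tag{C1}$$
$$\Pi\pi_1\pi_2b^2-2\Pi b\theta+(\Pi+\tau^2-\xi)\theta^2+2\tau\theta(\nu_1\psi_1-\nu_2\psi_2)+\sum_i\frac{\nu_i\pi_i\psi_i^2}{D_i}\le G\pi_1\pi_2H^2\theta.\tag{C2}$$
Assume also:

**(C3)** $\psi_i-\Gamma(\tau)\Omega(\nu_1)\to0$ uniformly as $\ell\to0$. Here $\Omega$ is continuous on $[0,1]$ and has mean $\bar\Omega\ge1$ for the probability density proportional to $\nu^{-s}(1-\nu)^s$.

Then $J(u;B)\ge J(U;B)$ for every competitor $u$ that is positive and locally Lipschitz in $\{z>0\}$ and satisfies $\tau(X,T(X))\in I$.

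*Proof. The Mayer field.* Since $\nabla u=\nabla V+V_t\nabla T$ and the leaves are solutions,
$$z^{1-2s}(|\nabla u|^2-|\nabla U|^2)=z^{1-2s}V_t^2|\nabla T|^2+\operatorname{div}\int_0^T2z^{1-2s}V_t\nabla V\,dt.\tag{9}$$

*The Hardy field.* In the coordinates $(\sigma,a_1,a_2,t)$ define
$$\mathcal Z=\frac{4s^2\tau zf^2}{G\sigma^2\ell^2\pi_1\pi_2}\Big[\theta(t\partial_t+\sigma\partial_\sigma)-\Pi b\,\sigma\partial_\sigma-\sum_i\nu_i\psi_i\partial_{a_i}\Big].$$
Let $(Z,Z^t)$ be its Cartesian components in $(X,t)$.

By (6), the prefactor times the volume density is a positive constant times $\sigma^{n/2-2}\tau\varpi G\rho_1\rho_2/\ell$. So (C1) says that $t\operatorname{div}_{X,t}\mathcal Z\le0$.

The $X$-component of $t\partial_t+\sigma\partial_\sigma$ is $X/2$. By (6), the $X$-component of the bracket therefore has squared length $\sigma/4$ times the left side of (C2). So (C2) says that $|Z|^2\le4Z^tz^{1-2s}V_t^2$.

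Since $Z^t=0$ at $t=0$, we obtain
$$\operatorname{div}\int_0^TZ\,dt\le Z\cdot\nabla T-Z^t\le z^{1-2s}V_t^2|\nabla T|^2.\tag{10}$$

Let $\Phi$ be the sum of the two integrals in (9) and (10). On $\{z\ge\epsilon\}$ it is bounded, has bounded support, and is locally Lipschitz off the axes. Cutting off the axes costs nothing, because their codimension is at least $3$. Hence
$$\int_{z>\epsilon}z^{1-2s}(|\nabla u|^2-|\nabla U|^2)\ge-\int_{z=\epsilon}\Phi^z.\tag{11}$$

*The boundary flux.* Change the variable of integration from $t$ to $f$. By (7),
$$-\Phi^z=\int_{u/z^s}^{U/z^s}N\,f\,df,\qquad N=4s\nu_1+O(a_1)+\frac{4s\tau\nu_1\nu_2}{G\pi_1\pi_2H}\big[\psi_1+\psi_2+\ell(\Pi b-\theta)\big].$$
Thus $|N|f\le C\nu_1f\le C\min(f,f^{1-2/s})$, which is integrable on $(0,\infty)$.

Fix $(x,y)$ off the axes, fix $f$, and let $z\to0$. Since $a_2/a_1\asymp f^{2/s}$ and $a_1a_2=z^2/\sigma\le Cz^2/|X|^2$, we get $\ell\to0$ and $H\to2$. By (5), $t\to Q$, and $\tau$ tends to a limit with the sign of $Q$. In the limit $f=Gr^{s/2}$, where $r=\nu_2/\nu_1$. The limit of $Nf$ therefore has total integral
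$$\Lambda(x,y)=2s^2\int_0^\infty\Big[\frac{G^2r^{s-1}}{1+r}+\frac{\tau G\Gamma\,\Omega\,r^s}{(1+r)^2}\Big]dr=\Lambda\big[G^2+(1-G^2)\bar\Omega\big].$$
As $G$ is decreasing, $\Lambda(x,y)\ge\Lambda$ where $Q>0$, and $\Lambda(x,y)\le\Lambda$ where $Q<0$.

By Cauchy–Schwarz, $u(x,y,z)=u(x,y,0)+o(z^s)$ for almost every $(x,y)$. So $u/z^s$ tends to $\infty$ or $0$ according as the trace is positive or zero. The same holds for $U$. By dominated convergence, the right side of (11) tends to
$$\int\Lambda(x,y)\big(1_{\{U>0\}}-1_{\{u>0\}}\big)\ge\Lambda\int\big(1_{\{U>0\}}-1_{\{u>0\}}\big).\qquad∎$$

We shall need one formula for $\mathcal A$. From $\mathcal R_i[m_i]=0$ we get
$$\frac{(\rho_iK_i)'}{\rho_i}=\frac{s_iK_i}{a_i}-\omega_i,\qquad\omega_i:=\hat\omega-\frac{s_i}2\Big(a_i+\frac{D_i(1-m_i)^2}{a_i}\Big).$$
The planar field $(a_1,a_2)/\ell^2$ is divergence free, and $s_1+s_2=0$. So for $\psi_1=\psi_2=FK_1K_2$,
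$$\mathcal A=F(\nu_1\omega_1K_2+\nu_2\omega_2K_1)-K_1K_2\sum_i\nu_i\partial_{a_i}F.\tag{12}$$

## 5. Proof of Theorem 1

Let $p=q=4$. Replace a competitor in $B\cap\{z>0\}$ by the solution of $\operatorname{div}(z^{1-2s}\nabla u)=0$ with the same boundary values. This does not increase $J$, and the result is positive and locally Lipschitz in $\{z>0\}$. So it suffices to verify the hypotheses of Proposition 5 with $I=(-\beta,\alpha)$.

### Step 1. Parameter bounds

Here $\kappa=2\delta>0$ and $\omega=3c$. Put $e=c\delta$ and $\zeta=1-3c^2$, so that $c\hat\omega=1-\zeta+se/2$. Lemma 3(b) gives
$$|s-2e|\le\zeta-\frac{se}2,\qquad2\delta<\hat\omega,\qquad6c\ge\frac{3\alpha+\beta}2\ge\sqrt3 .\tag{13}$$
The first inequality gives $c\hat\omega\le1$ and $\zeta\ge s^2/4$. The second then gives $e\le\frac12$ and $\delta\le2c$, so $\delta^2\le2e\le1$. Therefore
$$\frac{s^2}4\le\zeta\le\frac34,\qquad0.618\le\alpha<1<\beta\le1.619,\qquad\Pi\le\frac54 .$$
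The first inequality in (13) also gives $3c^2+\frac52e\le2$. Since $(c\beta)^2=c^2+e\,c\beta$, it follows that $c\beta\le0.82$.

Put $\bar c=(1+0.3\zeta)c$. We claim that
$$\bar c^2\le\tfrac13,\qquad\bar c\beta\le0.89,\qquad\gamma\le\bar c.\tag{14}$$
Expanding gives $\bar c^2\le(1-0.4\zeta)/3$. This proves the first bound, and the second when $\zeta\ge\frac14$. For $\zeta\le\frac14$ use $c\beta\le0.82$.

For the third bound, apply (2) on $(L_i,\infty)$ with $\tilde m=\bar c/a$. Since $D_i<0$ there, it suffices to show $\mathcal R_i[\tilde m]\le0$. At $a=1/|\tau|$,
$$-\mathcal R_i[\tilde m]=0.9\,c\zeta+h\tau+\bar c\tau^2,\qquad h=\Big(\frac s2-e\Big)+\Big(\frac s2\Pi\bar c^2-0.3\zeta e\Big).$$
Let $\varsigma=\sqrt{c\bar c}\in[0.319,0.578]$. The two terms in the last bracket both lie in $[0,1.54\varsigma^2\sqrt\zeta\,]$. Hence
$$|h|\le(0.434+1.54\varsigma^2)\sqrt\zeta\le1.89\,\varsigma\sqrt\zeta .$$
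By convexity, the last inequality needs checking only at the two endpoints. So $h^2\le3.6\,c\bar c\zeta$, which proves (14).

### Step 2. Two cutoff functions

Put
$$\Delta_i=1-c^2-c\delta_i\in(0,\tfrac54],\qquad A_i=1-\frac{\Delta_i}{11},\qquad B_i=\frac{\Delta_i}2+c^2\eta<1,$$
$$F_i=\Big(1-\frac{B_ia_i}{cA_i}\Big)_+ .$$
With $r=a_i/c$, the bound $m_i\ge1/(1+r)$ gives
$$M_i\ge1-B_ir-\Delta_i\frac{r(1-r)}{2(1+r)}.$$
The last fraction is at most $1/11$. When $B_ir\le1$, the whole last term is also at most $B_ir(1-B_ir)$. Therefore
$$A_iF_i\le M_i,\qquad F_i^2\le M_i.\tag{15}$$

Since $c(1-m_1)^2/a_1\le\frac14$ and $D_1\le1-a_1^2$, we have $c\omega_i\le W_i$, where
$$W_2=c\hat\omega,\qquad W_1=c\hat\omega+\tfrac s2(\tfrac14+c^2).$$
Using $e\le(s+\zeta)/2$ and $e\le\frac12$, we find
$$W_2+\frac{\Delta_2}2\le\frac43-\frac56\zeta,\qquad W_1+\frac{\Delta_1}2\le\frac43-\frac7{12}\zeta+s\Big(\frac{19}{24}-\frac\zeta6\Big).$$
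After multiplication by $1+0.3\zeta$, these are at most $\frac43-0.43\zeta$ and $\frac43-0.11\zeta+0.8s$ respectively.

Also $\Delta_2\le\frac23+\frac\zeta3$ and $\Delta_1\le\min(\frac54,\frac23+\frac56\zeta+\frac s2)$. Hence
$$1.42A_2\ge\tfrac43-0.05\zeta,\qquad1.42(1+0.7s)A_1\ge\tfrac43-0.11\zeta+0.8s.$$
Since $c\bar c/A_i\le0.377$, we conclude that
$$\frac{\bar c}c\sum_i\nu_i\frac{W_i+B_i}{A_i}\le1.42(1+0.7s\nu_1)+0.377\eta.\tag{16}$$

### Step 3. The field

Let $\hat\eta=\eta(1-\eta)$ for $\eta\le\frac12$, and $\hat\eta=\frac14$ otherwise. Put $(a_*,d)=(a_1,3L\hat\eta)$ for $\tau\ge0$ and $(a_*,d)=(a_2,2L\hat\eta)$ for $\tau<0$. With $b_0=3.2$ and $\theta_0=1.16$, define
$$P=\frac{M_1M_2}{1+da_*},\qquad b=\frac{b_0P}S,\qquad\theta=\frac{\theta_0P}S,$$
$$\psi_1=\psi_2=\psi=\frac{\Gamma\,\Omega\,F_1F_2K_1K_2}{1+da_*},\qquad\Omega=\frac{1+0.35s(1-s)}{1+0.7s\nu_1}.$$
These functions are $O(\pi_1\pi_2)$ by (8). The density in (C3) has mean $(1-s)/2$, so Jensen's inequality gives $\bar\Omega\ge1$. Thus (C3) holds.

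Put $v=1.0875\,\bar c$. By (14), $v\le0.63$ and $vL\le0.97$.

Let $\vartheta=\sinh(\log G)/\log G\ge1$. Since $|\log G|\le s\bar cL\eta/2$, we have $\Gamma\Omega\le\vartheta v$ and $\vartheta\le1+0.04\eta$. The bound $\vartheta^2\le\exp(\frac13\log^2G)$ gives
$$G\ge\vartheta^2\quad(\tau<0),\qquad G\ge(1-0.32\eta)\vartheta^2\quad(\tau>0).\tag{17}$$
Finally, (15), $K_i\le M_i$ and $\pi_im_i\le1$ give
$$0\le\psi\le\vartheta vP,\qquad\pi_i\psi^2/D_i\le\vartheta^2v^2P^2.\tag{18}$$

### Step 4. Verification of (C1)

By (12), (15) and (16), and since $vd\le0.49$,
$$\mathcal A/P\le\vartheta(1.55+0.41\eta+vd)\le1.55+0.51\eta+vd.$$
Here $\varpi=\Pi$, so the right side of (C1) equals
$$2(1+\tau^2)b-\tau\Pi\,\partial_\tau b+\tfrac s2\tau\Pi\gamma b.$$
The last term is nonnegative for $\tau>0$, and is at least $-0.93L\hat\eta P$ for $\tau<0$. Since $P$ is nonincreasing in $\eta$,
$$2(1+\tau^2)b-\tau\Pi\,\partial_\tau b-4\theta\ge P\Big[1.76+\frac{L^2\eta}S(1.44+3.2\eta)\Big].$$
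It therefore suffices to prove
$$0.51\eta+C_*L\hat\eta-\frac{L^2\eta}S(1.44+3.2\eta)\le0.21,\tag{19}$$
with $C_*=1.89$ for $0.618\le L\le1$, and $C_*=2.19$ for $1\le L\le1.619$.

For $\eta\ge\frac12$ the left side is decreasing, because $3.2L^2/(2+L^2)>0.51$.

For $\eta\le\frac12$ we have
$$\frac{L^2}S\ge\frac{\min(L,L^2)}{1+\eta},\qquad\frac{1.44+3.2\eta}{1+\eta}\ge1.44+1.17\eta .$$
If $L\le1$, the left side of (19) is then at most $\eta(1.131-1.61\eta)<0.2$. If $L\ge1$, it is at most $L\eta(1.26-3.36\eta)<0.2$. This proves (C1).

### Step 5. Verification of (C2)

Multiply (C2) by $S/P^2$. By (8), the right side becomes at least $4.64\,G(1+da_*)$.

Since $\pi_1\pi_2\le1+\xi$, the first three terms on the left become at most
$$E(\xi)=(1-\eta)(b_0-\theta_0)^2+\frac{\tau^2}S\theta_0^2+\xi\Big[(1-\eta)b_0^2-\frac{\theta_0^2}S\Big],$$
where $-\eta\le\xi\le L\eta a_*$. By (18), the fifth term becomes at most $\vartheta^2v^2S$. The fourth has the sign of $\xi$ and becomes at most $2\theta_0\vartheta vL\eta$.

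If $\xi\le0$, we use that $E$ is affine and $E(-\eta)=((1-\eta)b_0-\theta_0)^2$. This gives
$$E(\xi)\le(1-\eta)(b_0-\theta_0)^2+\eta\theta_0^2.$$
If $\xi\ge0$, the bound $1/S\ge0.8(1-\eta)$ and (17) show that the last term of $E$ is at most
$$9.17L\hat\eta a_*\le4.64\,G\,da_*.$$

So it suffices to show that $\vartheta^2E_0\le4.64\,G$, where
$$E_0=(1-\eta)(b_0-\theta_0)^2+v^2+\eta\Big[(vL)^2+\max\Big(\theta_0^2,\ \frac{L^2\theta_0^2}{1+L^2}+2\theta_0vL\Big)\Big].$$
This is affine in $\eta$. At $\eta=0$ it is at most $4.56$. At $\eta=1$ it is at most $4.60$ for $L=\beta$, and at most $2.93$ for $L=\alpha$. Now (17) gives (C2), and Theorem 1 follows. ∎

## 6. Proof of Theorem 2

Let $(p,q)=(4,3)$. Lemma 3(b) gives $5c\ge\alpha+\beta-\delta_+/2$. If $\delta>0$, it also gives $5c\ge\frac12(\alpha+\beta)+\frac52\delta$. In either case
$$c\ge(\alpha+\beta)/6.\tag{20}$$

We build a supersolution from first derivatives of $U$, in the spirit of Cabré [3]. Work at $t=0$. Let $\partial'$ and $\partial''$ denote the derivatives with respect to $|x|^2$ and $|y|^2$. Put
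$$A=\partial'U,\quad B=-\partial''U,\quad k=\frac B{A+B},\quad j=1-k,\quad\phi=\frac{AB}{A+B}.$$
For $\mathcal L=z^{2s-1}\operatorname{div}(z^{1-2s}\nabla\,\cdot\,)$, differentiating $\mathcal LU=0$ gives $\mathcal LA=-4\partial'A$ and $\mathcal LB=-4\partial''B$. With $\partial''A=-\partial'B$ we obtain
$$\mathcal L\phi=(A+B)\big[4(k\,\partial'k-j\,\partial''k)-2|\nabla k|^2\big].\tag{21}$$

Let $\mu_1=\frac{\alpha-a_1}{\alpha+\beta}$, $\mu_2=\frac{\alpha+a_2}{\alpha+\beta}$ and $\epsilon_i=\frac{m_i}{m_1+m_2}$. By (4) and (6),
$$\sigma\partial'\mu_i=\nu_i(1-\mu_i),\qquad\sigma\partial''\mu_i=-\nu_i\mu_i,\qquad\sigma|\nabla\mu_i|^2=4\nu_i\mu_i(1-\mu_i).$$
Hence
$$A+B=\frac{s(\alpha+\beta)U}{2\sigma\ell}(m_1+m_2),\qquad k=\epsilon_1\mu_1+\epsilon_2\mu_2.$$
Thus (21) becomes $\sigma\mathcal L\phi=2\chi\phi$, where
$$\chi=1-\sum_i\nu_i(1-2Y_i)(1-2r_iY_i),$$
$$Y_1=\frac{1-\mu_1}j\frac{\partial k}{\partial\mu_1},\quad Y_2=\frac{\mu_2}k\frac{\partial k}{\partial\mu_2},\quad r_1=\frac{j\mu_1}{k(1-\mu_1)},\quad r_2=\frac{k(1-\mu_2)}{j\mu_2}.$$
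Here $0\le r_i\le1$, and Lemma 3(c) gives $Y_i\le\epsilon_i$.

**Claim: $\chi\le1.12$.** The estimates used are symmetric in the two indices, so assume $h=\epsilon_1-\epsilon_2\ge0$. Put $N_1=\frac{a_1}{\beta+a_1}$ and $N_2=\frac{a_2}{\alpha+\beta}$. Using $k\ge\epsilon_2\mu_2$ and $\mu_2\ge N_1+N_2$, we get
$$\chi-1\le h\big[\nu_1(1-r_1)-\nu_2(1-r_2)\big]=h\Big[\frac{\epsilon_2N_1}k-\frac{\epsilon_1N_2}{j\mu_2}\Big]\le h\frac{(N_1-N_2/2)_+}{N_1+N_2}.$$
Let $R=m_1/m_2=\frac{1+h}{1-h}$. By Lemma 3(a) and (20), $R\le(1-N_1)(1+6N_2)$. Therefore
$$\frac{6N_2}{N_1}\ge\frac{R-1}{N_1}+\frac R{1-N_1}\ge\big(\sqrt{R-1}+\sqrt R\big)^2\ge4R-3=\frac{1+7h}{1-h}.$$
It follows that $\chi-1\le h(11-19h)_+/14<0.12$, as claimed.

Let $w=-V_t(\cdot,0)$, which solves $\mathcal Lw=0$. Let $H_0=K_1+K_2+c\ell$, the value of $H$ at $\tau=0$. Then
$$T_0:=(\alpha+\beta)\frac\phi w=\frac1{H_0}\Big(K_1+K_2+\ell^2\frac{m_1m_2}{m_1+m_2}\Big)$$
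is smooth and positive on $[0,\alpha]\times[0,\beta]$. The functions $v_i=-2\partial_{a_i}\log T_0$ equal $c$ at $a_1=a_2=0$. Put
$$P=\frac{H_0^2}4,\qquad E=\sum_i\nu_iD_iv_i^2=\sigma|\nabla\log T_0|^2,$$
and choose
$$\psi_i=\frac\Gamma cD_iv_iP,\qquad\theta=\Big(\frac9{16}+\frac E4+10^{-3}\Big)P,\qquad b=\theta+\frac32P.$$
Condition (C3) holds with $\Omega=1$.

By (6), the identity
$$\frac{\operatorname{div}(z^{1-2s}w^2\nabla\log T_0)}{z^{1-2s}w^2}=\frac{2\chi-E}\sigma$$
says that $\mathcal A=(\chi-E/2)P$ at $\tau=0$. So at $\tau=0$, conditions (C1) and (C2) read
$$\chi\le\tfrac98-0.002,\qquad\tfrac94+E\le\tfrac94+E+0.004 .$$
Both hold strictly. The function $P$ is bounded away from zero, and all terms converge uniformly as $\tau\to0$. Hence Proposition 5 applies on some interval $I=(-\tau_0,\tau_0)$.

For $|\tau|<\tau_0$, with $\tau_0$ small, we have $\sigma\asymp|X|^2$. Also (4) gives $|\nabla_{x,y}a_i|\le C\nu_i/|X|$ and $|\nabla\tau|\le C/|X|$. By (7) and (8), $|\nabla_{x,y}V|\le C|X||V_t|$.

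Take $C'$ large and then $\varepsilon$ small. The functions
$$\lambda\mapsto\pm V\big(X+\lambda\Psi(X),\ \pm(1-\lambda)C'\varepsilon|X|^2\big)$$
are nondecreasing on $[0,1]$. So the competitors in Theorem 2 satisfy $|T|\le C'\varepsilon|X|^2$, and thus $\tau(X,T(X))\in I$. Proposition 5 completes the proof. ∎
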